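# The attractor conjecture for toric Calabi–Yau threefolds and local del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all attractor Donaldson–Thomas invariants of every consistent brane tiling with a compact divisor, proving a conjecture of Descombes. We also prove the vanishing conjectures of Beaujard–Manschot–Pioline and Mozgovoy–Pioline for every geometric helix on every del Pezzo surface. The proof tests a self-stable module against degenerating families of point modules. An example shows that the vanishing fails for non-abelian orbifolds.

## 1. Introduction

Let $(Q,W)$ be a quiver with potential. Write $e_k$ for the dimension vector of the vertex simple $S_k$, and put
$$\langle d,e\rangle=\sum_{a:i\to j}(d_je_i-d_ie_j).$$
Call $d$ *central* if $\langle d,-\rangle=0$. The *attractor invariant* $\Omega_*(d)$ is the refined BPS invariant for a generic perturbation of the stability parameter $\theta_d=\langle d,-\rangle$. Attractor invariants determine the BPS invariants in all chambers [AB].

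Suppose that $(Q,W)$ describes a local Calabi–Yau threefold, and let $\delta$ be the class of a point. For local del Pezzo surfaces, Beaujard, Manschot and Pioline [BMP] conjectured that $\Omega_*(d)=0$ unless $d$ is some $e_k$ or is central. A stronger form allows only the $e_k$ and the multiples of $\delta$. These are Conjectures 1.1 and 1.2 of Mozgovoy–Pioline [MP], who also tested them on other toric threefolds. Descombes [De, Conjecture 3.9] proposed an exact formula for all toric threefolds with a compact divisor.

### Previous results

- Bousseau, Descombes, Le Floch and Pioline proved the conjecture for local $\mathbb P^2$ [BDLP]. An extension to local $\mathbb P^1\times\mathbb P^1$ is credited to Descombes in [LPR].
- Xing [Xi] proved it, by case-by-case dimension bounds, for one quiver of each of the five toric del Pezzo surfaces. The same paper treats the weak del Pezzo surface $\mathrm{PdP}_2$.
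- Descombes [De, Theorem 3.8] proved formula (1) below with its first sum replaced by an undetermined series. That series is invariant under Poincaré duality and is supported away from the multiples of $\delta$.

I know of no earlier proof for a threefold with several compact divisors, or for a non-toric del Pezzo surface.

### New results

**Theorem A.** *Let $(Q,W)$ come from a consistent brane tiling whose toric polygon has $i\ge1$ interior and $b$ boundary lattice points. Then*
$$\begin{aligned}\sum_d\Omega_*(d)x^d={}&\sum_kx^{e_k}+\big(\mathbb L^{3/2}+(b+i-3)\mathbb L^{1/2}+i\mathbb L^{-1/2}\big)\sum_{n\ge1}x^{n\delta}\\&+\mathbb L^{1/2}\sum_z\sum_{k\ne k'}\sum_{n\ge0}x^{n\delta+\alpha^z_{[k,k')}}.\end{aligned}\tag{1}$$

Here $z$ runs over the sides of the polygon. The zigzag paths belonging to $z$ cut the torus into cyclically ordered strips, and $\alpha^z_{[k,k')}$ is the indicator vector of the strips $k,\dots,k'-1$.

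**Theorem B.** *Let $S$ be a weak del Pezzo surface. Let $(E_1,\dots,E_n)$ be a full exceptional collection of vector bundles with*
$$\operatorname{Ext}^q(E_i,E_j\otimes K_S^{-p})=0\qquad(q>0,\ p\ge0).$$
*For the associated quiver with potential, $\Omega_*(d)=0$ unless $d$ is some $e_k$ or is central. If $S$ is del Pezzo, then $\Omega_*(d)=0$ unless $d$ is some $e_k$ or a multiple of $\delta=(\operatorname{rk}E_i)_i$.*

Theorem B covers every geometric helix in the sense of [BS], in all degrees. The value at $n\delta$ in Theorem A is taken from [De]; what is new there is the determination of the unknown series.

Central classes contribute nothing to nontrivial flow trees. So in both theorems the flow tree formula [AB] computes every BPS invariant of non-central class from the form $\langle-,-\rangle$ alone.

### Method

A related question arises in Davison's study of the Markov quiver [Da]. He compares the wall-crossing factorisation with what the vertex simples generate, and locates the excess in the moduli space of modules of dimension $(1,1,1)$. Attractor invariants measure such an excess numerically. We show that, for a noncommutative crepant resolution, the modules of the single dimension vector $\delta$ control it in every degree.

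The main new step is Proposition 3.3, an analogue of the negativity lemma of birational geometry. It forces a non-central self-stable module to occur inside *every* semistable limit of point modules. We also use Langton's approach to semistable reduction [La]. Section 5 uses arguments in the style of [BKR] and [CI]. Section 6 uses a low-degree computation, similar to Davison's, to show that the theorems do not extend to all noncommutative crepant resolutions.

## 2. Setting

### Stability and invariants

Let $J$ be the uncompleted Jacobi algebra, with vertex idempotents $1_i$. A finite-dimensional module $M$ is *$\theta$-semistable* if $\theta(M)=0$ and $\theta(M')\ge0$ for all submodules $M'$. The papers [MP, De] reverse both this inequality and the sign of $\theta_d$, which gives the same attractor condition. Semistable modules form an abelian category, and we call their Jordan–Hölder factors in it *stable factors*.

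Fix $d$. Let $\Pi\subset\mathbb Q^{Q_0}$ be a subspace and $\theta\in\Pi^\perp$. A *generic perturbation of $\theta$ in $\Pi^\perp$* is a rational $\theta'\in\Pi^\perp$ such that, for all $0\le e\le d+\delta$:

- $\theta'(e)$ has the sign of $\theta(e)$ whenever $\theta(e)\neq0$;
- $\theta'(e)=0$ only if $e\in\Pi$.

In this range of dimensions, $\theta'$-semistability implies $\theta$-semistability.

Let $\theta$ be a generic perturbation of $\theta_d$ in $d^\perp$. Let $[\mathfrak M_e^\theta]^{\rm vir}$ be the normalised compactly supported vanishing cycle cohomology of $\operatorname{Tr}W$ on the stack of $\theta$-semistable representations of dimension $e$. BPS invariants [DM] are defined, up to order $x^d$, by
$$\sum_{e\in\mathbb Q_{\ge0}d}[\mathfrak M^\theta_e]^{\rm vir}x^e=\operatorname{Exp}\Big(\sum_{e\in\mathbb Q_{>0}d}\frac{\Omega_\theta(e)\,x^e}{\mathbb L^{1/2}-\mathbb L^{-1/2}}\Big).$$
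Then $\Omega_*(d)=\Omega_\theta(d)$. This is independent of the perturbation [MP, Theorem 3.7].

Say that a nonzero module is *on the ray of $d$* if its dimension vector is proportional to $d$ and at most $d$. The critical points of $\operatorname{Tr}W$ are the $J$-modules. Hence $\Omega_*(d)=0$ if, for one generic perturbation, there is no semistable $J$-module on the ray of $d$.

If $Q$ has no loop at $k$, then $\Omega_*(e_k)=1$ and $\Omega_*(me_k)=0$ for $m>1$.

### The algebras

Our algebras have the following standard properties.

**(H1)** $J$ is 3-Calabi–Yau, and every finite-dimensional module $M$ has the standard resolution
$$0\to\bigoplus_iJ1_i\otimes M_i\to\bigoplus_{a:i\to j}J1_i\otimes M_j\to\bigoplus_{a:i\to j}J1_j\otimes M_i\to\bigoplus_iJ1_i\otimes M_i\to M\to0.$$
In particular, the Euler form on finite-dimensional modules is $\langle-,-\rangle$, and $\operatorname{Ext}^3(M,M')=\operatorname{Hom}(M',M)^*$.

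**(H2)** $J=\operatorname{End}_R(P)$ is a noncommutative crepant resolution of a normal Gorenstein affine threefold $\operatorname{Spec}R$. Here $P=\bigoplus P_i$ is reflexive, with $P_i=1_iP$ of rank $\delta_i>0$.

**(H3)** There is a point $0\in\operatorname{Spec}R$, with ideal $\mathfrak m$, such that a finite-dimensional module is nilpotent if and only if it is supported at $0$.

By (H3), $\mathfrak m$ lies in the arrow ideal. A module supported away from $0$ has no extensions with the $S_k$, so its dimension vector is central. In particular $\delta$ is central.

**Case (T): brane tilings as in Theorem A.** Properties (H1)–(H3) hold with $\delta=(1,\dots,1)$; see [Br, Da2, IU]. The algebra is positively graded. For generic $\theta\in\delta^\perp$, the moduli space of $\theta$-stable modules of dimension $\delta$ is a toric crepant resolution [IU], and the torus acts by rescaling arrows. Each term of $W$ acts as the character that vanishes to order one on every toric divisor.

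The quiver has no loops. To see this, fix $k$ and take $\theta\in\delta^\perp$ negative at all other vertices. The modules on a compact divisor are nilpotent with socle $S_k$, so every arrow leaving $k$ vanishes on that divisor. A term of $W$ containing a loop at $k$ would then vanish there to order at least two.

**Case (D): collections as in Theorem B.** Put $E=\bigoplus E_i$ and $\pi:X_0=\operatorname{Tot}K_S\to S$. Then $\pi^*E$ is a tilting bundle. Set
$$J=\operatorname{End}(\pi^*E)^{\rm op},\qquad R=\Gamma(X_0,\mathcal O),\qquad P=\Gamma(X_0,\pi^*E^\vee)^{\vee\vee}.$$
The algebra $J$ is the 3-Calabi–Yau completion of the directed algebra $A=\operatorname{End}(E)^{\rm op}$. It is a positively graded Jacobi algebra without loops, and it satisfies (H1)–(H3) [BS; Ke, Theorem 6.10; VdB].

Let $F_k\in D^b(S)$ correspond to the simple $A$-modules. Then $S_k$ corresponds to the pushforward of $F_k$ along the zero section. We have
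$$\begin{gathered}\chi_S(F_k,F_k)=1,\qquad\chi_S(F_k,F_j)=0\ \ (j>k),\qquad[\mathcal O_x]=\sum_j\delta_j[F_j],\\ \langle e_k,e_j\rangle=\chi_S(F_k,F_j)-\chi_S(F_j,F_k).\end{gathered}\tag2$$
By Riemann–Roch, $\langle-,-\rangle$ has rank two.

In both cases,
$$\gcd(\delta_j:j\ne k)=1\quad\text{for every }k.\tag3$$
This is clear in case (T). In case (D), let $g$ be the gcd. By (2), $0=\chi_S(\mathcal O_x,\mathcal O_x)\equiv\delta_k^2\pmod g$. Also $\gcd(g,\delta_k)=1$, since the $E_j$ generate $K_0(S)$. Hence $g=1$.

### Semi-invariants

For $F=\bigoplus(J1_i)^{m_i}$, write $[F]=(m_i)_i$. King's criterion [Ki] and the fact that semi-invariants are spanned by determinants [SV, DZ] give the following.

**(SI)** *If $\theta$ is rational and $B$ is $\theta$-semistable, there are $m\ge1$ and a map $f:F\to F'$ of such projectives with $[F]-[F']=m\theta$ and $\operatorname{Hom}(f,B)$ invertible.*

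## 3. Limits of point modules

This section uses only (H1)–(H3).

Let $U\subset\operatorname{Spec}R\setminus\{0\}$ be the locus where $P$ is locally free. Its complement has codimension at least two. Put $O=\mathbb C[[t]]$ and $K=\mathbb C((t))$.

An *arc* is a map $\operatorname{Spec}O\to\operatorname{Spec}R$ sending the closed point to $0$ and the generic point into $U$. Every irreducible closed subset that contains $0$ and meets $U$ contains an arc: normalise a suitable curve in it.

Given an arc, put $V=P\otimes_RK$, so that $J\otimes_RK=\operatorname{End}_K(V)$. A *lattice* is a $J$-stable $O$-lattice $N\subset V$. The image of $P\otimes_RO$ is one. The reduction $\bar N=N/tN$ is a nilpotent module of dimension $\delta$.

Fix a lattice $N_0$, and define
$$[N]=\underline\dim\,(N/N')-\underline\dim\,(N_0/N')$$
for any lattice $N'\subset N\cap N_0$. Thus $[t^{-1}N]=[N]+\delta$. For $\theta\in\delta^\perp$, call $N$ *$\theta$-minimal* if it minimises $\theta([N])$.

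**Lemma 3.1.** *The vectors $[N]$ take finitely many values modulo $\mathbb Z\delta$, so $\theta$-minimal lattices exist. A lattice $N$ is $\theta$-minimal if and only if $\bar N$ is $\theta$-semistable.*

*Proof.* The image of $J\otimes_RO$ contains $t^c\operatorname{End}_O(N_0)$ for some $c$. So a lattice contained in $N_0$ but not in $tN_0$ contains $t^cN_0$. This proves finiteness.

Submodules of $\bar N$ correspond to lattices between $N$ and $t^{-1}N$, so minimality implies semistability. Conversely, if $N\subset N'$, intersecting $N'$ with the $t^{-j}N$ filters $N'/N$ by modules that embed in $\bar N$. Semistability then gives $\theta([N'])\ge\theta([N])$. Every lattice contains $N$ after rescaling. ∎

For nilpotent $M$, the groups $\operatorname{Ext}^p_J(M,N)$ are finitely generated over $O$ and killed by a power of $\mathfrak m$. So they are finite-dimensional. Put $\chi(M,N)=\sum_p(-1)^p\dim\operatorname{Ext}^p_J(M,N)$. Additivity gives
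$$\chi(M,N)=\chi(M,N_0)+\langle\underline\dim M,[N]\rangle.\tag4$$

**Lemma 3.2.** *If $f:F\to F'$ and $[F]\ne[F']$, then $\operatorname{Hom}(f,V)$ is not invertible for some arc.*

*Proof.* Consider the map $g=\operatorname{Hom}_J(f,P)$ of reflexive $R$-modules. If it is not generically invertible, any arc will do. If its determinant vanishes on a prime divisor through $0$, take an arc in that divisor.

Otherwise $g_{\mathfrak m}$ is an isomorphism in codimension one, hence an isomorphism. Since $\operatorname{Hom}_R(P_i,P)=J1_i$, applying $\operatorname{Hom}_R(-,P)$ shows that $f_{\mathfrak m}$ is an isomorphism. Applying $\operatorname{Hom}_J(-,S_i)$ then gives $[F]=[F']$, a contradiction. ∎

**Proposition 3.3 (negativity).** *Let $M$ be nilpotent, with non-central dimension vector $d$. For every arc and every $\theta_d$-minimal lattice $N$, we have $\chi(M,N)<0$. Consequently*
$$\operatorname{Hom}(M,\bar N)\neq0\quad\text{or}\quad\operatorname{Hom}(\bar N,M)\ne0.$$

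*Proof.* Write $\theta=\theta_d$, and let $G_\bullet$ be the resolution of $M$ in (H1). Then $\sum_p(-1)^p[G_p]=\theta$.

The complex $\operatorname{Hom}_J(G_\bullet,P)$ has cohomology supported at $0$. On $U$ it is therefore an exact complex of vector bundles. It determines a nowhere vanishing section $\tau$ of its determinant
$$L=\bigotimes_i(\det P_i|_U)^{\theta_i}.$$

The lattice $N$ gives a lattice $\bigotimes_i(\det N_i)^{\theta_i}$ in $L\otimes K$, and hence a valuation $\operatorname{ord}_N$. We claim that
$$\operatorname{ord}_N\tau=\chi(M,N).$$
Indeed, $\operatorname{Hom}_J(G_\bullet,N)$ is a direct sum of complexes $O\xrightarrow{t^a}O$ placed in degrees $p,p+1$. Each contributes $(-1)^{p+1}a$ to both sides.

By Lemma 3.1 and (SI), there is $f:F\to F'$ with $[F]-[F']=m\theta$ and $\operatorname{Hom}(f,\bar N)$ invertible. Thus $\sigma=\det\operatorname{Hom}(f,P)$ is a section of $L^m$ with $\operatorname{ord}_N\sigma=0$. Write
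$$\sigma=r\tau^m,\qquad r\in\Gamma(U,\mathcal O)=R.$$
Since $\theta\ne0$, Lemma 3.2 shows that $r$ vanishes identically on some arc. Hence $r\in\mathfrak m$. On the given arc we obtain
$$m\,\chi(M,N)=-\operatorname{ord}_t(r)<0.$$

So $\operatorname{Ext}^1(M,N)$ or $\operatorname{Ext}^3(M,N)$ is nonzero, and $t$ acts nilpotently on both. Apply $\operatorname{Hom}(M,-)$ to $0\to N\xrightarrow tN\to\bar N\to0$. In the first case $\operatorname{Hom}(M,\bar N)\ne0$. In the second, $\operatorname{Ext}^3(M,\bar N)=\operatorname{Hom}(\bar N,M)^*\ne0$. ∎

**Lemma 3.4.** *Let $0\ne\theta\in\delta^\perp$ be rational, and let $B$ be $\theta$-semistable. There is an arc such that, for every $\theta$-minimal $N$, some stable factor of $\bar N$ is not a stable factor of $B$.*

*Proof.* Choose $f$ for $B$ by (SI), and an arc for $f$ by Lemma 3.2. Then $\operatorname{Hom}(f,\bar N)$ is not invertible.

If $B'\subset B$ and $\theta(B')=0$, then $\operatorname{Hom}(f,B')$ is injective between spaces of equal dimension. Hence $\operatorname{Hom}(f,-)$ is invertible on all stable factors of $B$, and so on all their iterated extensions. Thus $\bar N$ is not such an extension. ∎

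## 4. Non-central dimension vectors

We are now in case (T) or (D). Fix a non-central $d$, put $\Pi=\mathbb Qd+\mathbb Q\delta$, and let $\theta'$ be a generic perturbation of $\theta_d$ in $\Pi^\perp$.

**Proposition 4.1.** *If there is a $\theta'$-semistable module on the ray of $d$, then $e_k\in\Pi$ for some $k$.*

*Proof.* The stable factors of this module have classes in $\Pi$. One of them, $T$, has class $ad+b\delta$ with $a>0$. It is indecomposable and non-central, hence nilpotent.

Every $\theta'$-minimal lattice is $\theta_d$-minimal, by Lemma 3.1. Proposition 3.3 and the stability of $T$ therefore give:

> $(*)$ For every arc and every $\theta'$-minimal $N$, the module $T$ is a submodule or a quotient of $\bar N$.

**Case (T).** Consider an arrow $i\to j$. Since $i\ne j$, Lemma 3.2 gives an arc on which the map $V_i\to V_j$ is not invertible. These spaces are one-dimensional, so the map is zero. By $(*)$, the arrow acts by zero on $T$. This holds for every arrow, so $T$ is a vertex simple.

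**Case (D).** Choose $x\in S$ outside the $(-2)$-curves and the base locus of $|-K_S|$. Use the arc given by the formal neighbourhood $\gamma:\operatorname{Spec}O\to X_0$ of $x$ in the fibre of $\pi$. Then $\mathfrak mO=tO$.

*Step 1: a bound at each vertex.* For a lattice $N$ and a vertex $k$, define lattices $N^{k-}\subset N\subset N^{k+}$ that differ from $N$ only at $k$:

- $1_kN^{k-}$ is the sum of the images of the arrows into $k$;
- $1_kN^{k+}$ consists of the vectors of $V_k$ that every arrow sends into $N$.

By (H1), $N/N^{k-}\cong\operatorname{Ext}^3(S_k,N)$. Also
$$N^{k+}/N\cong\operatorname{Hom}(S_k,V/N)\cong\operatorname{Ext}^1(S_k,N).$$
Let $l_k(N)=\dim N/N^{k-}$ and $u_k(N)=\dim N^{k+}/N$.

As there are no loops, every arrow maps $N^{k+}$ into $N^{k-}$. Hence so does $\mathfrak m$, and so does $t$. Therefore
$$-\chi(S_k,N)\le l_k(N)+u_k(N)\le\delta_k.\tag5$$

*Step 2: the bound is attained.* Take $N_0=\operatorname{Hom}(\pi^*E,\gamma_*O)$. Let $N^{(k)}$ be obtained from $N^{(0)}=N_0$ by multiplying the components $1,\dots,k$ by $t^{-1}$. These are lattices, because $\bar N_0$ is a module over the directed algebra $A$. We have $N^{(n)}=t^{-1}N_0$.

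Since $\gamma$ meets the zero section transversally,
$$\chi(S_k,N_0)=-\operatorname{rk}F_k=-\sum_{j\le k}\delta_j\chi_S(F_k,F_j).$$
By (2) and (4), it follows that $\chi(S_k,N^{(k-1)})=-\delta_k$. So $N^{(k-1)}$ and $N^{(k)}$ are $\theta_{e_k}$-minimal. Moreover, by (4) and (5),
$$l_k(N)+u_k(N)=\delta_k\quad\text{for every }\theta_{e_k}\text{-minimal }N.\tag6$$

*Step 3: a polygon.* Use bars for images of dimension vectors in the symplectic plane $\mathbb R^{Q_0}/\ker\langle-,-\rangle$. Let $p(N)$ be the image of $[N]$, and let $\Delta$ be the convex hull of the finitely many points $p(N)$. (Compare the polygons attached to exceptional collections in [HP].)

The points $p(N^{(0)}),\dots,p(N^{(n)})$ form a closed path with steps $\delta_k\bar e_k$, and these steps span the plane. By Step 2,
$$\langle\bar e_k,\,q-p(N^{(k)})\rangle\ge0\qquad\text{for all }q\in\Delta.$$
So the path runs along $\partial\Delta$, always in the same direction. It therefore covers $\partial\Delta$.

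By $(*)$ there are $\theta'$-minimal lattices $N'\subset N''$ with $N''/N'\cong T$. Both are $\theta_d$-minimal, and $p(N'')-p(N')=a\bar d\ne0$. So the face of $\Delta$ minimising $\theta_d$ is an edge $\{q+s\bar d:0\le s\le\ell\}$. For $\theta_d$-minimal $N$, write $p(N)=q+s(N)\bar d$.

Let $I$ be the set of vertices $k$ for which $\bar e_k=c_k\bar d$ with $c_k>0$. The edge is covered by the steps indexed by $I$, so
$$\ell\le\sum_{k\in I}c_k\delta_k.$$

*Step 4: conclusion.* Let $N$ be $\theta_d$-minimal. It is $\theta_{e_k}$-minimal for each $k\in I$. Since $\theta_d(e_k)=0$ for $k\in I$, the lattices
$$N^-=\bigcap_{k\in I}N^{k-},\qquad N^+=\sum_{k\in I}N^{k+}$$
are also $\theta_d$-minimal. By (6), $s(N^+)-s(N^-)=\sum_{k\in I}c_k\delta_k\ge\ell$. Hence $s(N^-)=0$, and
$$s(N)=\sum_{k\in I}c_kl_k(N).\tag7$$

Now let $N$ be $\theta'$-minimal and $k\in I$. If $\theta'(e_k)>0$, minimality gives $l_k(N)=0$. If $\theta'(e_k)<0$, it gives $u_k(N)=0$, so $l_k(N)=\delta_k$.

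If $\theta'(e_k)\ne0$ for all $k\in I$, then (7) shows that $s$ is constant on $\theta'$-minimal lattices. But $s(N'')-s(N')=a>0$. So $\theta'(e_k)=0$ for some $k$, and $e_k\in\Pi$ by genericity. ∎

**Theorem 4.2.** *Suppose that $d$ is non-central and is not a multiple of any $e_k$. For a suitable generic perturbation of $\theta_d$ in $d^\perp$, there is no semistable module on the ray of $d$. Hence $\Omega_*(d)=0$.*

*Proof.* We use a generic perturbation $\theta''$ of $\theta'$ in $d^\perp$. By Proposition 4.1 we may assume that $\Pi=\mathbb Qe_k+\mathbb Q\delta$. Since $e_k\notin\mathbb Qd$, we can choose $\theta''(e_k)>0$.

Suppose that $M$ is $\theta''$-semistable and on the ray of $d$. Its direct summands are also on that ray, so they are non-central and $M$ is nilpotent. Furthermore $M$ is $\theta'$-semistable and has no quotient $S_k$.

Apply Lemma 3.4 to $\theta'$ and $B=M\oplus S_k$, and take a $\theta'$-minimal lattice $N$ on the resulting arc. Replacing $N$ by the sublattice generated by its components away from $k$ preserves minimality, since $\theta'(e_k)=0$. So we may assume that $\bar N$ has no quotient $S_k$.

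The stable factors of $\bar N$ have classes in $\Pi$. By (3), exactly one of them is not supported at the vertex $k$, and all the others are copies of $S_k$. By the choice of arc, that one factor is not a stable factor of $M$.

The image of any map between $M$ and $\bar N$, in either direction, is therefore a direct sum of copies of $S_k$. Neither module has $S_k$ as a quotient, so all such maps vanish. This contradicts Proposition 3.3. ∎

## 5. Central dimension vectors

Assume case (T), or case (D) with $S$ del Pezzo. Fix a central $d\notin\mathbb Q\delta$. Then $\Pi=\mathbb Qd+\mathbb Q\delta$ consists of central vectors. Choose successively:

- $\theta'$, a generic perturbation in $\Pi^\perp$ of $0$ in case (T), and of some nonzero $\theta_{e_k}$ in case (D);
- $\theta_+$, a generic perturbation of $\theta'$ in $\delta^\perp$ with $\theta_+(d)>0$;
- $\theta''$, a generic perturbation of $\theta'$ in $d^\perp$ with $\theta''(\delta)<0$.

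Since $\theta_d=0$, we have $\Omega_*(d)=\Omega_{\theta''}(d)$.

We use the following result [VdB, Theorem 6.3.1], which extends [BKR]. The main component $X$ of the moduli space of $\theta_+$-stable modules of dimension $\delta$ is a projective crepant resolution of $\operatorname{Spec}R$. Its universal module $\mathcal V=\bigoplus\mathcal V_i$ gives an equivalence
$$\mathbf R\Gamma(\mathcal V\otimes-):D^b(X)\to D^b(J).$$
Let $\Phi$ be the inverse. Then $\Phi(J1_i)=\mathcal V_i^\vee$, and $\Phi(\mathcal V_x)=\mathcal O_x$ for the fibre $\mathcal V_x$ at $x$.

For $\xi\in\delta^\perp$ put $L_\xi=\bigotimes_i(\det\mathcal V_i)^{\xi_i}$. These classes span $\operatorname{Pic}(X)_{\mathbb Q}$, since the $\mathcal V_i$ generate $K_0(X)$. For a module $M$ of dimension $e$, and a compactly supported sheaf $G$ of dimension at most one, (H1) and Riemann–Roch give
$$\det\Phi(M)\cong L_{\theta_e}^{-1},\qquad\xi\big(\underline\dim\,\mathbf R\Gamma(\mathcal V\otimes G)\big)=L_\xi\cdot[G].\tag8$$

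If every $\mathcal V_x$ is $\xi$-semistable, then $L_\xi$ is semiample. This applies to $\xi=\theta'$. Let $\varphi:X\to Y$ be the Stein factorisation of the map recording the $\theta'$-stable factors of $\mathcal V_x$. It contracts exactly the complete curves $C$ with $L_{\theta'}\cdot C=0$.

**Lemma 5.1.** *In case (D), $\varphi$ contracts no curve. In case (T), either it contracts no curve, or its exceptional locus is a single divisor $\mathbb P^1\times\mathbb A^1$. In the latter case this divisor lies in an open set on which $\varphi$ is the standard contraction*
$$T^*\mathbb P^1\times\mathbb A^1\to(\mathbb C^2/\pm1)\times\mathbb A^1.$$

*Proof.* Let $C$ be contracted. For all $\xi\in\Pi^\perp$ near $\theta'$, the class $L_\xi$ is nef. The linear function $\xi\mapsto L_\xi\cdot C$ vanishes at $\theta'$, so it vanishes on $\Pi^\perp$. By (8), the class of $\mathcal O_C$ lies in $\Pi$.

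It follows that all contracted curves are numerically proportional. Since $\Pi$ is central, it also follows that
$$D\cdot C=\pm\chi(\mathcal O_D,\mathcal O_C)=0\quad\text{for every compact divisor }D.\tag9$$

*Case (D).* The crepant resolutions $X$ and $X_0$ are isomorphic in codimension one. Let $S'\subset X$ be the strict transform of $S$, which is the only exceptional divisor. By (8), $L_{\theta_{e_k}}=\mathcal O(-hS')$, where $h$ is the generic multiplicity of $\Phi(S_k)$ along $S'$.

Pull $\mathcal V$ back to an arc transverse to $S'$ at a general point. This gives a $\theta_{e_k}$-minimal lattice $N$ with $\chi(S_k,N)=-h$. So $h>0$ by Proposition 3.3, and $-S'$ is semiample.

The section ring of $-S'$ equals that of the ample divisor $-S$ on $X_0$. So there is a small birational morphism $X\to X_0$. It is an isomorphism because $X_0$ is smooth. Every complete curve in $X_0$ has $S\cdot C=K_S\cdot C<0$, so none satisfies (9).

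*Case (T).* The variety $X$ is given by a unimodular triangulation of the polygon, and $\varphi$ erases the edges corresponding to contracted curves. Let $uw$ be such an edge, with opposite vertices $p,q$. Write
$$p+q+\alpha u+\beta w=0,\qquad\alpha+\beta=-2,\qquad\alpha\le\beta.$$
The coefficients are the intersection numbers of the curve with the toric divisors. Interior lattice points correspond to compact divisors. So by (9), each point with nonzero coefficient lies on the boundary of the polygon.

If $\alpha\le-3$, then $u$ is interior to the triangle $pqw$, which is impossible.

If $\alpha=-1$, the four points form a unit square in suitable lattice coordinates. Let $v$ be an interior lattice point of the polygon, and let $v'$ be the nearest point of the square. Then $v'$ is a vertex of the square, and it lies strictly between $v$ and a point of the square. So $v'$ is interior to the polygon, which is again impossible.

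Hence $\alpha=-2$, and $p,u,q$ are consecutive points on one side. The edge $uw$ is the only interior edge at $u$, and different choices of $u$ give non-proportional curve classes. So at most one edge is erased. Its two adjacent triangles give the stated open set. ∎

We will use the following consequence of the acyclicity lemma. On a smooth threefold, consider a three-term complex of vector bundles whose cohomology is supported in dimension at most one. It is a resolution of a sheaf that is zero or of pure dimension one.

**Lemma 5.2.** *Let $T$ be $\theta'$-stable with class in $\Pi$, and not isomorphic to any $\mathcal V_x$. Then $\Phi(T)$ is supported on finitely many contracted curves.*

*Proof.* The support of $\Phi(T)$ is compact. It contains the closed set
$$Z_T=\{x:\operatorname{Hom}(T,\mathcal V_x)\ne0\ \text{ or }\ \operatorname{Hom}(\mathcal V_x,T)\ne0\}.$$
For $x\in Z_T$, the module $T$ is a proper submodule or a proper quotient of $\mathcal V_x$. The sign of $\theta_+(T)$ allows at most one of these two possibilities.

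Now $\operatorname{Ext}^p(\Phi T,\mathcal O_x)=\operatorname{Ext}^p(T,\mathcal V_x)$. By duality, $\Phi(T)$ is therefore locally a three-term complex of bundles. Away from $Z_T$ it is locally a two-term complex in degrees $-2,-1$.

Call $T$ *large* if $Z_T$ contains a divisor, and suppose first that $T$ is not large. Away from $Z_T$, the support of $\Phi(T)$ is the zero divisor of the determinant of the two-term complex. The closure of this divisor is effective and compact. It is principal by (8), because $T$ is central. A function in $R$ cannot have a nonempty finite zero set, so the divisor is empty.

Thus $\Phi(T)$ is supported on $Z_T$, and is a shift of a pure one-dimensional sheaf $G$. By (8), $L_{\theta'}\cdot[G]=\pm\theta'(T)=0$. Since $L_{\theta'}$ is nef, every component of the support is contracted.

It remains to exclude large modules. There are finitely many, since each is a stable factor of $\mathcal V_x$ for all $x$ in one of the finitely many compact prime divisors. Suppose that such a divisor $D$ lies in $Z_T$.

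By Lemma 5.1, $D$ is not contracted, and a general $x\in D$ lies on no contracted curve. The stable factors of $\mathcal V_x$ vary with $x\in D$. So for general $x$, the strictly semistable module $\mathcal V_x$ has a stable factor $T'$ that is not large. By the first part, $\Phi(T')$ is supported on contracted curves.

In case (D) there are no such curves. In case (T), the only vectors in $\Pi$ with entries in $\{0,1\}$ are $0$, $\underline\dim T$, $\delta-\underline\dim T$ and $\delta$. So $T$ and $T'$ are the only stable factors of $\mathcal V_x$, and $T'$ is a submodule or a quotient. Then $x\in Z_{T'}$ lies on a contracted curve, a contradiction. ∎

**Theorem 5.3.** *In case (D), $\Omega_*(d)=0$. In case (T), $\Omega_*(d)\in\{0,\mathbb L^{1/2}\}$.*

*Proof.* If there is no $\theta''$-stable module on the ray of $d$, there is no semistable one, and $\Omega_*(d)=0$. So let $M$ be such a stable module. It is $\theta'$-semistable, with stable factors of class in $\Pi$. By Lemma 5.2, $\Phi(M)$ is supported on finitely many fibres of $\varphi$.

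We claim that $\operatorname{Hom}(\mathcal V_x,M)=0$ for all $x$. The image of such a map is $\theta'$-semistable, of class $ad+b\delta$, say. As a quotient of the $\theta_+$-stable module $\mathcal V_x$, it has $a\le0$. As a submodule of $M$, it has $b\le0$. So it is zero.

Hence $\Phi(M)$ is locally a complex of bundles in degrees $-2,-1,0$. It is therefore a pure one-dimensional sheaf on contracted curves. This is impossible in case (D).

In case (T), write $C_z=\mathbb P^1\times\{z\}$ for the contracted curves. Since $\operatorname{End}M=\mathbb C$, functions on $(\mathbb C^2/\pm1)\times\mathbb A^1$ act on $\Phi(M)$ by scalars. So $\Phi(M)$ is a sheaf on one scheme-theoretic fibre, which is a reduced curve $C_z$. Thus $\Phi(M)=\mathcal O_{C_z}(j)$ for some $j$.

Changing $j$ changes the class by a nonzero multiple of $\delta$. So all stable modules on the ray of $d$ have the same $j$ and the same class $d_0$.

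The set of $z$ for which $\mathcal O_{C_z}(j)$ gives a stable module is nonempty, open and torus-invariant. So it contains every $z\ne0$. It also contains $0$. Indeed, the moduli space of semistable modules is projective over the affine quotient. Taking a limit under the positive grading therefore gives a nilpotent semistable module of class $d_0$, which must correspond to $\mathcal O_{C_0}(j)$.

The semistable modules of class $md_0\le d$ are thus the iterated extensions of the $\mathcal O_{C_z}(j)$. On $T^*\mathbb P^1$, the sheaf $\mathcal O_{\mathbb P^1}(j)$ has only scalar endomorphisms and has $\operatorname{Ext}^1=0$. So the functor
$$G\mapsto\mathcal O_{\mathbb P^1}(j)\boxtimes G,$$
on finite-length sheaves on $\mathbb A^1$, is bijective on $\operatorname{Hom}$ and $\operatorname{Ext}^1$.

We obtain a morphism from the smooth stack $[\mathfrak{gl}_m/\mathrm{GL}_m]$ to the semistable critical stack of class $md_0$. It is bijective on points, automorphism groups and tangent spaces, so it is an isomorphism.

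In particular $\operatorname{Tr}W$ is Morse–Bott there. Its normalised vanishing cycle sheaf is the intersection complex of the critical stack, twisted by a local system of order at most two. The twist is trivial because $[\mathfrak{gl}_m/\mathrm{GL}_m]$ is simply connected.

The generating series on the ray is therefore that of the one-loop quiver with zero potential. Its BPS invariants are $\mathbb L^{1/2}$ for $m=1$ and $0$ for $m>1$. ∎

**Proof of Theorem B.** Combine Theorems 4.2 and 5.3 with the values $\Omega_*(me_k)$ from Section 2. ∎

**Proof of Theorem A.** For multiples of $\delta$, formula (1) is part of [De, Theorem 3.8]. For any other $d$, that theorem says that
$$\Omega_*(d)=n_d\mathbb L^{1/2}+\Omega^{\rm sym}(d).$$
Here $n_d$ is the multiplicity of $x^d$ in the last sum of (1), and $\Omega^{\rm sym}(d)$ is self-dual.

By Theorems 4.2 and 5.3 and the values $\Omega_*(me_k)$, the invariant $\Omega_*(d)$ is $1$ if $d$ is some $e_k$, and is $0$ or $\mathbb L^{1/2}$ otherwise. No nonzero multiple of $\mathbb L^{1/2}$ is self-dual. So $\Omega^{\rm sym}(d)$ is $1$ for $d=e_k$ and $0$ otherwise. ∎

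## 6. Failure for a non-abelian orbifold

Properties (H1)–(H3) alone do not imply the vanishing.

**Proposition 6.1.** *Let $G=\mathbb Z/7\rtimes\mathbb Z/3\subset\mathrm{SL}_3(\mathbb C)$ be generated by $\frac17(1,2,4)$ and a cyclic permutation of the coordinates. Let $\rho,\rho'$ be its two irreducible representations of dimension three. For the McKay quiver with its standard potential [Gi], the vector $d=e_\rho+e_{\rho'}$ is non-central and $\Omega_*(d)=1$.*

*Proof.* Choose a weight basis $v_w$ of $\rho\oplus\rho'$, indexed by $w\in(\mathbb Z/7)^\times$, on which $\mathbb Z/3$ acts by $v_w\mapsto v_{2w}$. Let $\rho$ have weights $1,2,4$.

A representation of dimension $d$ is an equivariant triple of operators
$$x_uv_w=c(w,w+u)\,v_{w+u}\qquad(u=1,2,4),$$
where $v_0=0$ and $c(2w,2w')=c(w,w')$. There are five parameters:

- two loops, $s=c(1,2)$ and $s'=c(3,5)$;
- two arrows $\rho\to\rho'$, namely $a_1=c(1,3)$ and $a_2=c(1,5)$;
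- one arrow $\rho'\to\rho$, namely $b=c(3,4)$.

Summing over triangles gives, up to sign,
$$\operatorname{Tr}W=\operatorname{Tr}x_1[x_2,x_4]=s^3-s'^3+3b(a_2s'-a_1s).$$
We have $\theta_d(e_\rho)=1$ and $\theta_d(e_{\rho'})=-1$. So $d$ is non-central, and stability means $b\neq0$.

Setting $b=1$ identifies the moduli space with $\mathbb A^4$. There $\operatorname{Tr}W$ has a single critical point, the origin, and it is nondegenerate. Hence $\Omega_*(d)=1$. ∎
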